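# Instance-Optimal Estimation in High-Dimensional Finite Gaussian Mixtures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how accurately the mixing measure of a Gaussian location mixture can be estimated, at each individual mixing measure and in every dimension. The mixture has at most $k$ components with bounded means. Nothing is assumed about separation or weights. The rate is expressed through a matrix fixed-point equation that records how much of each direction the data reveal. A single confidence set attains it everywhere, and an oracle that knows the truth up to two indistinguishable rotation orbits cannot do better. Both statements hold up to constant factors in the error and the sample size, with no logarithmic loss. The same matrix determines which pairs of mixtures can be distinguished up to rotation. As consequences, we solve the adaptation problem of Doss, Wu, Yang and Zhou and find the exact separation exponents for clusters of any shape.

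## 1 Introduction

A finite mixture describes a population through a few unobserved groups, and parameter estimation aims to recover those groups. In the Gaussian location model, the observations are independent vectors in $\mathbb R^d$ with density
$$p_G(x)=\sum_{j=1}^k\pi_j\,\phi(x-\theta_j),\qquad G=\sum_{j=1}^k\pi_j\delta_{\theta_j},$$
where $\phi$ is the standard normal density. We measure errors in the mixing measure $G$ by the Wasserstein distance $W_1$.

**Density estimation and parameter estimation.** A standard approach is to estimate $p_G$ and then apply an inequality between the Hellinger and Wasserstein distances [8, 13]. On the line, the minimax rate from $n$ observations is $n^{-1/(4k-2)}$. It improves to $n^{-1/(4(k-k_0)+2)}$ when the atoms form $k_0$ separated groups, and one estimator attains all these rates [7, 18].

In high dimension, Doss, Wu, Yang and Zhou [5] proved that the minimax rate is $(d/n)^{1/4}+n^{-1/(4k-2)}$. They left adaptation to separation open. Their result also shows that passing through the density is wasteful, since the Hellinger rate $\sqrt{d/n}$ yields only $(d/n)^{1/(4k-2)}$.

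**The roles of geometry and dimension.** Nguyen, Le, Rinaldo and Ho [11] asked how the rate depends on the particular $G$. For a cluster of $k$ means at scale $\Delta$, they bound the error of maximum likelihood by $\sqrt{d\log n/n}\,\Delta^{-(2k-1)}$ for large $n$. They give other exponents for other arrangements. Related work treats sparse means [14] and, in fixed dimension, equal weights [9] and unknown covariances [12]. These results give upper bounds, or minimax rates over prescribed classes. They do not identify the best accuracy at a given $G$ when $d$ grows.

**Goal of the article and contributions.** We find that accuracy. Following the two-point benchmarks of Cai and Low [3], we compare with an oracle that is told the answer up to two candidates. Two points cannot capture the cost of dimension, so our candidates are two rotation orbits.

- *Instance-optimal estimation.* A rate $\rho_n(G)$, computed from the moments of $G$, characterizes the oracle's error. One procedure attains it at every $G$ (Theorems 1 and 2, Corollary 1).
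- *Testing up to rotation.* Two mixtures can be distinguished up to rotation exactly when their moments, after a contraction that depends on $G$, differ by order $n^{-1/2}$ under every alignment.
- *Single-cluster regime.* The rate has three terms, whose exponents are interpolation degrees of the cluster (Corollary 2 and Table 1).
- *Multi-cluster regime.* The procedure attains $(d/n)^{1/4}+n^{-1/(4(k-k_0)+2)}$ without knowing $k_0$, and $\sqrt{d/n}$ when $k_0=k$ (Corollary 3). This answers the question in [5].

**Table 1.** Rates for a centered cluster at scale $\Delta$ when $d/n$ is small. The factor $n^{-1/2}$ is omitted.

| Configuration | Upper bound in [11] | Exact rate |
|---|---|---|
| $k$ collinear means | $\sqrt{d\log n}\,\Delta^{-(2k-1)}$ | $\sqrt d\,\Delta^{-1}+\Delta^{-(2k-2)}$ |
| $k$ affinely independent means | $\sqrt{d\log n}\,\Delta^{-(2k-1)}$ | $\sqrt d\,\Delta^{-1}+\Delta^{-2}$ |
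| 7 general means in a plane | $\sqrt{d\log n}\,\Delta^{-13}$ | $\sqrt d\,\Delta^{-1}+d^{1/4}\Delta^{-3}+\Delta^{-4}$ |

## 2 Preliminaries

**Assumptions.** The parameter space $\mathcal G$ consists of all probability measures with at most $k$ atoms in the ball of radius $R$ about the origin of $\mathbb R^d$. It therefore covers both the exact-specified and the over-specified setting. The constants $C,c>0$ depend only on $k$, $R$ and a confidence level $\delta$, unless we say otherwise.

**Notation.** We write $\|\cdot\|$ for the Euclidean or Frobenius norm, $\|\cdot\|_p$ for the $L^p$ norm, and $O(t)$ for an object of norm at most $Ct$. The symbol $\preceq$ denotes the semidefinite order, and $P_E$ is the projection onto a subspace $E$. The image of $G$ under a linear map $T$ is $TG$. A *rotation* is any orthogonal map, and $[G]$ is the set of rotations of $G$.

Put $m=2k-1$ and
$$M_\ell(G)=\int\theta^{\otimes\ell}dG,\qquad D(G,G')=\max_{1\le\ell\le m}\|M_\ell(G)-M_\ell(G')\|.$$
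By [5, Theorem 4.2], $D(G,G')$ is comparable on $\mathcal G$ to the Hellinger distance between $p_G$ and $p_{G'}$, uniformly in $d$. In particular, $D$ is a metric.

We also use the block matrix with $d$ rows
$$b_T(G)=\Big[\int\theta\,\big((T\theta)^{\otimes\ell}\big)^{\top}dG\Big]_{\ell=0}^m,\qquad b(G)=b_I(G).$$
For maps $T,T'$ of bounded operator norm, telescoping gives
$$\|M_\ell(TG)-M_\ell(T'G)\|\le C\|(T-T')b(G)\|,\qquad \ell\le m+1.\tag{1}$$
Given orthonormal coordinates and a word $w=(y_1,\dots,y_\ell)$ of coordinate indices, let $\theta_w=\theta_{y_1}\cdots\theta_{y_\ell}$. A subword is obtained by deleting letters.

The first two lemmas are variants of moment bounds in [5, 18].

**Lemma 1.** *Let $\nu$ be a signed measure with at most $2k$ atoms, all of norm at most $R'$. For every word $w$,*
$$\Big|\int\theta_w\,d\nu\Big|\le(1+R')^{2k|w|}\max_v\Big|\int\theta_v\,d\nu\Big|,$$
*where $v$ ranges over the subwords of $w$ of length at most $m$.*

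**Lemma 2.** *Let $\mu$ be a probability measure and $\nu$ a finite signed measure, both on the centered ball of radius $R'$ in a Euclidean space. Then*
$$\int\frac{(\nu*\phi)^2}{\mu*\phi}\le e^{3R'^2}\sum_{\ell\ge0}\frac{2^\ell}{\ell!}\|M_\ell(\nu)\|^2.$$

For $k$-atomic measures in a ball of bounded radius, the two lemmas give
$$\mathrm{KL}(p_{G'},p_G)\le C\,D(G,G')^2.\tag{2}$$

The last lemma compares two mixtures of product measures. It reduces the comparison to the estimation of one latent variable.

**Lemma 3.** *Let $\mu_t=(1-t)G+tG'$ and $g_t=d(G'-G)/d\mu_t$. Under $\mathbb P_t$, draw a nuisance variable $U$ from a fixed law and, independently, i.i.d. $\theta^{(i)}\sim\mu_t$. Then draw the $X_i$ independently from a fixed kernel applied to $(U,\theta^{(i)})$. The laws of $X_{1:N}$ under $\mathbb P_0$ and $\mathbb P_1$ are at total variation distance at most*
$$2\sqrt N\sup_{0<t<1}\big\|\mathbb E_t[g_t(\theta^{(1)})\mid X_{1:2N}]\big\|_2.$$

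## 3 Instance-Optimal Rates

### 3.1 The Rate Function

Fix a reference sample size $n$ and put $\tau=\sqrt{d/n}$. For $Q\succeq0$, define
$$\Lambda_G(Q)=\frac nd\sum_{\ell=0}^m\iint\theta\,\theta'^\top(\theta^\top Q\theta')^\ell\,dG(\theta)\,dG(\theta')=\tau^{-2}\,b_{Q^{1/2}}(G)\,b_{Q^{1/2}}(G)^\top.$$

**Definition 1.** Let $\psi(Y)=Y(I+Y)^{-1}$. The *visibility matrix* $Q_G$ is the largest solution of
$$Q=\psi\big(d^{-1/2}I+\Lambda_G(Q)\big).\tag{3}$$

The right side of (3) is monotone in $Q$, so its iterates started at $I$ decrease to $Q_G$. We have $\tfrac12d^{-1/2}I\preceq Q_G\prec I$. On the orthogonal complement of the atoms of $G$, the matrix $Q_G$ is the scalar $\psi(d^{-1/2})$.

An eigenvalue of $Q_G$ near one marks a direction that the data locate well. A small eigenvalue marks a direction with which an estimate can be only weakly correlated. Equation (3) is a nonasymptotic analogue of the state evolution equations used in Bayesian clustering [10].

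**Definition 2.** The *local neighborhood* of $G$ is
$$\mathcal N_n(G)=\big\{G'\in\mathcal G:\ D(Q_G^{1/2}G,\ Q_G^{1/2}G')\le n^{-1/2}\big\}.$$
The *rate* at $G$ is $\rho_n(G)=S_n(G)+\Omega_n(G)$, where
$$S_n(G)=\int\big\|(I+\Lambda_G(I))^{-1/2}\theta\big\|\,dG,\qquad\Omega_n(G)=\max_{G'\in\mathcal N_n(G)}W_1(G,G').$$

The term $S_n$ is the cost of orienting the mixture, and $\Omega_n$ is the cost of finding its shape. Both are rotation invariant and can be computed in at most $2k$ dimensions, with $n$ and $d$ as scalar parameters.

### 3.2 Upper and Lower Bounds

Let $\bar P_G^N$ be the law of $N$ observations from a uniformly random rotation of $G$. Fix $\delta\in(0,1/10]$. The next two theorems hold for all $n,d\ge1$, with an integer $L$ and a constant $C$ that depend only on $k,R,\delta$.

**Theorem 1.** *Let $N\ge Ln$. There is a randomized, rotation-equivariant confidence set $\widehat{\mathcal C}\subset\mathcal G$, built from $N$ observations, with the following property. For every $G\in\mathcal G$, with probability at least $1-\delta$:*

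*(a) (Coverage) $G\in\widehat{\mathcal C}$.*

*(b) (Shape) Every element of $\widehat{\mathcal C}$ has a rotation in $\mathcal N_n(G)$.*

*(c) (Diameter) The $W_1$-diameter of $\widehat{\mathcal C}$ is at most $C\rho_n(G)$.*

**Theorem 2.** *Let $N\le n/L$ and $G\in\mathcal G$.*

*(a) (Testing) Every $G'\in\mathcal N_n(G)$ satisfies $\mathrm{TV}(\bar P_G^N,\bar P_{G'}^N)\le\delta$.*

*(b) (Estimation) There is $G'\in\mathcal N_n(G)$ such that every estimator $\widehat G$ based on $N$ observations satisfies*
$$\sup_{H\in[G]\cup[G']}\mathbb P_H\big(W_1(\widehat G,H)\ge\rho_n(G)/C\big)\ge2/5.$$

Call $G'$ *indistinguishable* from $G$ if $\mathrm{TV}(\bar P_G^N,\bar P_{G'}^N)\le1/10$. The *oracle risk* $\mathcal R_N(G)$ is the infimum of the numbers $r$ with the following property. For each indistinguishable $G'$, some estimator has error at most $r$ with probability at least $2/3$ throughout $[G]\cup[G']$. That estimator may depend on both $G$ and $G'$.

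**Corollary 1.** *For every $G\in\mathcal G$,*
$$\mathcal R_N(G)\le C\rho_n(G)\quad(N\ge Ln),\qquad\mathcal R_N(G)\ge\rho_n(G)/C\quad(N\le n/L).$$
*With $L^2N$ observations, any element of $\widehat{\mathcal C}$ has error at most $C\,\mathcal R_N(G)$ with probability at least $1-\delta$.*

**Remark 1.** (1) Suppose that no rotation of $G'$ lies in $\mathcal N_n(G)$. By Theorem 1, checking whether $\widehat{\mathcal C}$ meets $[G']$ distinguishes $[G]$ from $[G']$, with both errors at most $\delta$. Theorem 2(a) is the converse. The local accuracy for any rotation-invariant quantity, such as the weights or the minimum separation, is therefore governed by its oscillation on $\mathcal N_n(G)$.

(2) The diameter in Theorem 1 is optimal. The proof of Corollary 1 shows that, for $N\le n/L$, no equivariant confidence set with coverage $0.9$ can have diameter below $\rho_n(G)/C$ with probability $0.9$ at even one $G$.

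(3) For $k=1$ and $d\le n$, the formula gives $\rho_n(\delta_\theta)\asymp\min(\|\theta\|,\sqrt{d/n})+d^{1/4}n^{-1/2}$. This is the familiar size of an adaptive confidence ball for a normal mean; compare [2].

## 4 Geometric Regimes

### 4.1 Single-cluster Regime

Fix $k\ge2$ distinct points $x_j$ in the unit ball that span $\mathbb R^r$, and positive weights $\pi_j$ with $\sum_j\pi_jx_j=0$. Let $h_1$ be the least degree at which polynomials on $\mathbb R^r$ can take arbitrary values at these points. Let $h_2$ be the least degree at which they can take arbitrary values and gradients. Always $h_1\le k-1$ and $h_2\le2k-1$.

**Corollary 2.** *Let $d>r$, $0<\Delta\le\min(1,R/2)$ and $G=\sum_j\pi_j\delta_{\Delta x_j}$. If $d/n$ is below a threshold depending on $(x,\pi,R,\Delta)$, then*
$$\rho_n(G)\asymp\frac1{\sqrt n}\left(\frac{\sqrt d}{\Delta}+\frac{d^{1/4}}{\Delta^{h_1}}+\frac1{\Delta^{h_2-1}}\right).$$
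*The implied constants depend only on $(x,\pi,R)$.*

**Remark 2.** The three terms come from tilting the cluster, bending it out of its span, and deforming it within its span.

Collinear points have $(h_1,h_2)=(k-1,2k-1)$, and affinely independent points have $(1,3)$. Seven general points in a plane have $(3,5)$, because seven general double points impose independent conditions on plane quintics [1]. This gives Table 1. In its last row the middle term dominates when $\Delta^{-4}\ll d\ll\Delta^{-8}$.

In fixed dimension, $h_1$ appears in work on Vandermonde matrices [4], and a Jacobian order analogous to $h_2$ appears in [12].

### 4.2 Multi-cluster Regime

**Corollary 3.** *Suppose that the atoms of $G$ form $k_0$ groups, each of mass at least $w_0$, and that atoms in different groups are at least $D_0$ apart. Then, with $C$ depending also on $w_0$ and $D_0$,*
$$\rho_n(G)\le C\big\{(d/n)^{1/4}+n^{-1/(4(k-k_0)+2)}\big\}.$$
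*If $k_0=k$, then $\rho_n(G)\le C\sqrt{d/n}$.*

**Remark 3.** The second term is necessary already on the line [7]. The first is necessary when $k_0<k$, $d$ is large and $\tau$ is small. Indeed, splitting one atom by $\pm\sqrt\tau$ in a new direction gives $S_n\ge c\sqrt\tau$, and Step 3 of Appendix A.3 applies to this one orbit. The case $k_0=1$ recovers the rate of [5].

## 5 Proof Sketches

### 5.1 Proof Sketch of Theorem 1

We start with principal component analysis. We then repeatedly enlarge the subspace by correlating fresh data with polynomials in the coordinates found so far. The first enlargement is the range finder of He and Cheng [6], who introduced it for density estimation. We show that $k$ further rounds capture each direction at least as well as $Q_G$ prescribes, up to a constant factor and the floor $d^{-1/2}$. A final round fixes the angles between this subspace and the span of any candidate. The candidate can then be rotated into $\mathcal N_n(G)$.

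### 5.2 Proof Sketch of Theorem 2

We keep the well-located directions fixed and embed the others at random. Both hypotheses may be far from every product measure, so a second-moment comparison with a null model is not available. Lemma 3 instead reduces the problem to inner products between two posterior draws of the embedding. A cavity argument, in the spirit of [15], bounds these inner products by the eigenvalues of $Q_G$. The term $S_n$ comes from Fano's inequality within one orbit.

## 6 Discussion

The results describe the difficulty of parameter recovery at every bounded finite Gaussian location mixture. Minimum separation alone does not determine that difficulty: the rows of Table 1 share the same scale $\Delta$ but have different rates.

Our constants grow very quickly with $k$, and the upper and lower bounds use sample sizes that differ by a constant factor. The procedure needs one eigendecomposition, some empirical averages, and the solution of a system of polynomial inequalities whose size depends only on $k$. It is not intended as a practical algorithm. We make no claim about maximum likelihood or about unknown covariances.

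# Appendices

## A Proofs

In the proofs, $C$ and $c$ do not depend on $L$, provided $L$ is large enough. We fix a large constant $d_0$ and treat $d<d_0$ separately.

### A.1 Preliminary Results

*Proof of Lemma 1.* List the atoms as $z^1,\dots,z^{2k}$, with repetitions if necessary. If $w=(y_1,\dots,y_\ell)$ and $\ell\ge2k$, then
$$\prod_{i\le2k}(\theta_{y_i}-z^i_{y_i})\prod_{i>2k}\theta_{y_i}$$
vanishes at every atom. Expanding it expresses $\int\theta_w\,d\nu$ through shorter subwords, with coefficients of total absolute value at most $(1+R')^{2k}$. Induction on $\ell$ finishes the proof. ∎

*Proof of Lemma 2.* Let $z$ be the mean of $\mu$. Jensen's inequality gives $\mu*\phi\ge e^{-R'^2/2}\phi(\cdot-z)$. Also,
$$\int\frac{(\nu*\phi)^2}{\phi(\cdot-z)}=\iint e^{\langle\theta-z,\theta'-z\rangle}d\nu\,d\nu=\sum_\ell\frac1{\ell!}\Big\|\int(\theta-z)^{\otimes\ell}d\nu\Big\|^2.$$
By the binomial expansion and Cauchy–Schwarz, the squared norm is at most $2^\ell\sum_j\binom\ell jR'^{2(\ell-j)}\|M_j(\nu)\|^2$. Summing over $\ell$ gives the claim. ∎

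*Proof of Lemma 3.* Let $f$ be a $[0,1]$-valued function of $N$ observations. By exchangeability we may take it symmetric. For $M\ge N$, let $f_M$ be its average over the $N$-subsets of $X_{1:M}$. These U-statistics form a reverse martingale under $\mathbb P_t$. Hence some $M\in(N,2N]$ satisfies $\|f_M-f_{M-1}\|_2\le N^{-1/2}$.

The variable $g_t(\theta^{(M)})$ is centered and independent of $X_{1:M-1}$. Therefore
$$\frac d{dt}\mathbb E_tf=M\,\mathbb E_t\big[f_M\,g_t(\theta^{(M)})\big]=M\,\mathbb E_t\big[(f_M-f_{M-1})\,g_t(\theta^{(M)})\big].$$
Condition on $X_{1:2N}$, apply Cauchy–Schwarz, and integrate over $t$. ∎

### A.2 Proof of Theorem 1

Define the Hermite tensors by $e^{\langle u,x\rangle-\|u\|^2/2}=\sum_\ell\langle\mathcal H_\ell(x),u^{\otimes\ell}\rangle/\ell!$. Then $\mathbb E\mathcal H_\ell(X)=M_\ell(G)$. For $\ell\le m+1$, the contraction of $\mathcal H_\ell(X)$ with unit vectors $u_1,\dots,u_\ell$ has variance at most $C$, since it is a polynomial with bounded coefficients in the $\langle u_i,X\rangle$. All moments below are estimated by averaging these statistics.

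Split the sample into $k+4$ batches of size $N_0=\lfloor N/(k+4)\rfloor$. Put $\epsilon=N_0^{-1/2}$ and $\tau_0=\sqrt d\,\epsilon$, so that $\tau_0^2\le C\tau^2/L$. Equivariance can be enforced by rotating the data uniformly at random and rotating the output back.

If $d<d_0$, estimate $M_1,\dots,M_m$ and keep the measures that match the estimates within $C\epsilon$. With probability $1-\delta$, this set contains $G$. For large $L$ it then lies in $\mathcal N_n(G)$, because $Q_G\preceq I$. From now on, assume $d\ge d_0$.

*Step 1 - Construction.* Use the initial batch to estimate $M_2(G)$, and let $P_0$ project onto the top $k$ eigenvectors of the estimate. For $j=1,\dots,k+2$, use a fresh batch as follows.

- Estimate $b_{P_{j-1}}(G)$, writing $P_{j-1}\theta$ in an orthonormal basis of the range of $P_{j-1}$.
- Add independent $N(0,\epsilon^2)$ noise to each entry, and call the result $\hat b_j$.
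- Let $P_j$ project onto the span of the columns of $\hat b_1,\dots,\hat b_j$.

All ranks and numbers of columns are bounded in terms of $k$. Put $P=P_{k+1}$, $\bar P=P_{k+2}$, and
$$B=[\hat b_1,\dots,\hat b_{k+2}],\qquad B(G')=[b_{P_0}(G'),\dots,b_{P_{k+1}}(G')].$$
Let $\tilde P$ project onto the sum of the ranges of $P_0$ and $\bar P$. The last batch gives estimates $\widehat M_\ell$ of $M_\ell(\tilde PG)$.

For a large constant $C_0$, let $\widehat{\mathcal C}$ consist of those $G'\in\mathcal G$ that are supported in a $k$-dimensional subspace $E'$ with
$$\|B-B(G')\|\le C_0\tau_0,\qquad\|P_{E'}B-B(G')\|\le C_0\epsilon,\tag{4}$$
$$\|M_\ell(\tilde PG')-\widehat M_\ell\|\le C_0\epsilon\qquad(1\le\ell\le m+1),\tag{5}$$
$$\|(I-P)b(G')\|\le C_0\tau_0.\tag{6}$$

*Step 2 - Coverage.* Fix a $k$-dimensional subspace $E$ containing the atoms of $G$, and put $\xi_j=\hat b_j-b_{P_{j-1}}(G)$. Apply Markov's inequality conditionally on the earlier batches. With probability at least $1-\delta/3$,
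$$\|\xi_j\|\le C\tau_0,\qquad\|P_E\xi_j\|\le C\epsilon,\qquad\|P_E(I-P_1)\xi_j\|\le C\epsilon,\tag{7}$$
the last bound being for $j\ge2$, and $G$ satisfies (4) and (5).

The empirical second-moment matrix of $N_0$ vectors with bounded sub-Gaussian norm has expected operator-norm error at most $C(\tau_0+\tau_0^2)$ [17, Section 4.7]. Since $M_2(G)$ has rank at most $k$, Weyl's inequality bounds the operator norm of $(I-P_0)M_2(G)(I-P_0)$ by twice that error. So, with probability at least $1-\delta/3$,
$$\int\|(I-P_0)\theta\|^2dG\le C\min(1,\tau_0+\tau_0^2)\le C\tau_0.\tag{8}$$

Because of the added noise, each column of $B$ lies at distance at least $\tau_0/2$ from the span of $E$ and the preceding columns, except with probability $C/d$. The singular values of $(I-P_E)B/\tau_0$ then have product at least $c$, and each is at most $C$ by (7). Thus
$$\sigma_{\min}(B)\ge c\tau_0.\tag{9}$$
For large $d_0$, all these events hold together with probability at least $1-\delta$. We work on their intersection.

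It remains to check (6) for $G$, which we do as in [6]. By construction, $\|(I-P_1)b_{P_0}(G)\|\le C\tau_0$. For a unit vector $x$ with $P_1x=0$, put $s=x^\top M_2(G)x$. Splitting the second $x$ with $P_0$ and using (8) gives $s\le C\tau_0+C\sqrt{s\tau_0}$. Hence (8) also holds for $P_1$. By Cauchy–Schwarz,
$$\|(I-P_1)b(G)\|\le\|(I-P_1)b_{P_0}(G)\|+C\!\int\!\|(I-P_1)\theta\|\,\|(I-P_0)\theta\|\,dG\le C\tau_0.\tag{10}$$
Since $P\succeq P_1$, this proves (a).

*Step 3 - Comparing the subspace with $Q_G$.* In this step all matrices act on $E$. Write $Q_j=P_EP_jP_E$ and $\Lambda=\Lambda_G$. We prove that
$$Q_G\preceq C\,(Q_{k+1}+d^{-1/2}I).\tag{11}$$

Consider the monotone map
$$\Phi(Y)=2Q_1+2d^{-1/2}I+2(I-Q_1)\Lambda(Y)(I-Q_1).$$
By (10), $(I-Q_1)\Lambda(I)(I-Q_1)\preceq(C/L)I$. So $\Phi$ maps $\{0\preceq Y\preceq5I\}$ into itself. On this set its derivative is a positive linear map with $\Phi'(Y)[I]\preceq\eta I$, where $\eta=C/L$. Thus $\Phi$ is a contraction in operator norm, and it has a unique fixed point $Y_*$.

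Write $I=Q_1+(I-Q_1)$. Since $Q_G\preceq I$ and $Q_G\preceq d^{-1/2}I+\Lambda(Q_G)$, we get $Q_G\preceq\Phi(Q_G)$. Iterating gives $Q_G\preceq Y_*$.

We next show that $k$ iterations from zero reach $Y_*/2$. Put $Y_j=\Phi^j(0)$ and $Z_j=Y_*-Y_j$, so that $0\preceq Z_j\preceq Y_*$. Telescoping the tensor powers in $\Lambda$ gives $Z_{j+1}\preceq\Phi'(Y_*)[Z_j]$. Since $\Phi$ has degree at most $m$, we also have $\Phi'(Y_*)[Y_*]\preceq mY_*$.

Work in an eigenbasis of $Y_*$, with eigenvalues $y_1\ge\dots\ge y_k$. Suppose that $(Z_j)_{ii}\le\eta_jy_i$ for $i\le j$, which is vacuous for $j=0$ with $\eta_0=0$. A positive semidefinite $k\times k$ matrix is at most $k$ times its diagonal. Hence
$$Z_j\preceq k(\eta_jY_*+y_{j+1}I),\qquad Z_{j+1}\preceq k(m\eta_jY_*+\eta\,y_{j+1}I).$$
The hypothesis therefore holds at $j+1$ with $\eta_{j+1}=k(m\eta_j+\eta)$. For large $L$ we obtain $Z_k\preceq k\eta_kY_*\preceq Y_*/2$. Consequently $Q_G\preceq2Y_k$.

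Finally, we compare $Y_j$ with the subspaces. For $j\ge2$, the matrix $W=(I-P_1)\hat b_j$ has its columns in the range of $P_j$. Its norm is $O(\tau_0)$ by (7) and (10). Thus $WW^\top\preceq C\tau_0^2P_j$. Also $P_EW=(I-Q_1)b_{P_{j-1}}(G)+O(\epsilon)$ by (7). It follows that
$$(I-Q_1)\Lambda(Q_{j-1})(I-Q_1)\preceq C(Q_j+d^{-1}I).$$
For $0\preceq Q\preceq I$ we have $\Lambda(Q+d^{-1/2}I)\preceq\Lambda(Q)+Cd^{-1/2}\Lambda(I)$. Induction now gives $Y_j\preceq C(Q_{j+1}+d^{-1/2}I)$ for $j\le k$. This proves (11).

*Step 4 - Aligning a candidate.* Fix $G'\in\widehat{\mathcal C}$ and its subspace $E'$. Let $U,U'\in\mathbb R^{d\times k}$ have orthonormal columns spanning $E,E'$. Put
$$A=\bar PU,\qquad A'=\bar PU',\qquad\Xi=A-A'.$$
By the singular value decomposition, we may choose the bases so that $A^\top A'$ is symmetric and positive semidefinite. We claim that
$$\|\Xi\|\le Cd^{-1/4},\qquad\|\Xi A'^\top B\|\le C\epsilon,\qquad\|\Xi^\top B\|\le Cd^{1/4}\epsilon.\tag{12}$$

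Let $K=AA^\top-A'A'^\top=\bar P(P_E-P_{E'})\bar P$. By (4) and (5),
$$KB=\bar P\big(B(G)-B(G')\big)+O(\epsilon)=O(\epsilon).$$
Then (9) gives $\|K\|\le Cd^{-1/2}$.

We use a standard Procrustes computation; compare [16]. With $\bar A=A+A'$, we have $2K=\Xi\bar A^\top+\bar A\Xi^\top$. Moreover, $\bar A^\top\Xi$ is symmetric and $\bar A^\top\bar A\succeq\Xi^\top\Xi$. Therefore
$$2\|K\|^2=\|\Xi\bar A^\top\|^2+\|\bar A^\top\Xi\|^2\ge\|\Xi\bar A^\top\|^2\ge\|\Xi\Xi^\top\|^2.$$
This proves the first bound in (12). It also shows that $\Xi A^\top=O(d^{-1/2})$.

By (4), $B-A'A'^\top B=\bar P(I-P_{E'})B=O(\tau_0)$. Put $Z=\Xi A'^\top B$. Since $\Xi^\top A'=A'^\top\Xi$, we obtain
$$A\Xi^\top B=AA'^\top Z+O(\epsilon),\qquad\Xi^\top B=A'^\top Z+O(d^{1/4}\epsilon).$$
Now $K=\Xi A'^\top+A\Xi^\top$, so $(I+AA'^\top)Z=O(\epsilon)$. The inverse of $I+AA'^\top$ is $I-A(I+A'^\top A)^{-1}A'^\top$, which has operator norm at most 2. This proves the rest of (12).

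*Step 5 - Bounding the contracted moments.* Let $H=U^\top G$ and $H'=U'^\top G'$, both on $\mathbb R^k$. The measure $G''=UH'$ is a rotation of $G'$. We show that it lies in $\mathcal N_n(G)$.

Put $\beta=U^\top b_P(G)$ and $\beta'=U'^\top b_P(G')$. By (4), they equal $A^\top\hat b_{k+2}$ and $A'^\top\hat b_{k+2}$ up to $O(\epsilon)$. Hence (12) gives
$$\Xi\beta'=O(\epsilon),\qquad\beta-\beta'=O(d^{1/4}\epsilon).\tag{13}$$

By (6) and the symmetry of moment tensors, inserting $P$ in any slot of $M_\ell(G)$ or $M_\ell(G')$ changes it by $O(\tau_0)$, for $\ell\le m+1$. Thus $b(H)=\beta T+O(\tau_0)$ and $b(H')=\beta'T'+O(\tau_0)$ for some contractions $T,T'$. It follows that
$$\Xi\,b(H')=O(d^{1/4}\epsilon),\qquad\int\|\Xi a\|^2dH'(a)\le\|\Xi\,b(H')\|\,\|\Xi\|\le C\epsilon.\tag{14}$$
Also $(U-U')\beta=b_P(G)-b_P(G')+U'(\beta'-\beta)=O(\tau_0)$, so
$$(U-U')\,b(H)=O(\tau_0).\tag{15}$$

For $0\le s\le\ell\le m$, define
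$$T_{\ell,s}=\int a^{\otimes s}\otimes(PUa)^{\otimes(\ell-s)}\,d(H'-H)(a).$$
We claim that $\|T_{\ell,s}\|\le Cd^{s/4}\epsilon$. Note that $PU=PU'+P\Xi$.

- *Case $s=0$.* Replace $PU$ by $PU'$ in the integral against $H'$. The terms with one factor $\Xi$ are $O(\epsilon)$ by (13), and those with more are $O(\epsilon)$ by (14). What remains is $M_\ell(PG')-M_\ell(PG)$, which is $O(\epsilon)$ by (5).
- *Case $s=1$.* The same replacement costs $O(d^{1/4}\epsilon)$ by telescoping and (14). What remains is a block of $\beta'-\beta$.
- *Case $s\ge2$.* By (1), (5) and (6), $M_\ell(U'H')-M_\ell(UH)=O(\tau_0)$. By (1) and (15), $M_\ell(UH)-M_\ell(U'H)=O(\tau_0)$. Since $U'$ is an isometry, $M_\ell(H')-M_\ell(H)=O(\sqrt d\,\epsilon)$, which suffices.

By (11), $U^\top Q_GU\preceq C(U^\top PU+d^{-1/2}I)$. Taking tensor powers,
$$\big\|M_\ell(Q_G^{1/2}G'')-M_\ell(Q_G^{1/2}G)\big\|^2\le C\sum_{s=0}^\ell d^{-s/2}\|T_{\ell,s}\|^2\le C\epsilon^2.$$
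This is at most $1/n$ for large $L$, which proves (b).

*Step 6 - Bounding $W_1$ and conclusion.* By (15),
$$\|(U-U')a\|\le C\|(I+\Lambda_G(I))^{-1/2}Ua\|\qquad\text{for all }a\in\mathbb R^k.$$
The right side is a $C$-Lipschitz function of $Ua$. Integrating against $H'$ gives $W_1(G',G'')\le C\{S_n(G)+W_1(G'',G)\}$. Since $W_1(G'',G)\le\Omega_n(G)$, part (c) follows. ∎

### A.3 Proof of Theorem 2

*Step 1 - Visible and thin directions.* Fix $G'\in\mathcal N_n(G)$. The span of the atoms of $G$ and $G'$ is invariant under $Q_G$. Use coordinates in an orthonormal eigenbasis $(e_y)$ of this span, with eigenvalues $q_y$. For a word $w$, let $q_w$ be the product of the $q_y$ over its letters.

Call $y$ *thin* if $q_y<1/2$, and *visible* otherwise. Let $V$ be the span of the visible directions, and number the thin directions $1,\dots,r$. Lemma 1, applied to $Q_G^{1/2}(G'-G)$, gives
$$q_w\Big(\int\theta_w\,d(G'-G)\Big)^2\le C/n\qquad(|w|\le m+1).\tag{16}$$

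We claim that, for $t\in[0,1]$, thin $x$ and $|w|\le m$,
$$\Big(\int\theta_x\theta_w\,d\mu_t\Big)^2\le C\tau^2\min(1,\ q_x/q_w).\tag{17}$$
By (3), $e_x^\top\Lambda_G(Q_G)e_x\le q_x/(1-q_x)\le2q_x$. This gives the bound $C\tau^2q_x/q_w$ at $t=0$. It extends to all $t$ by (16), because $1/(nq_x)\le4\tau^2q_x$.

Taking $w=(x)$ now gives $\int\theta_x^2\,d\mu_t\le C\tau$. If $w$ contains a thin letter, the bound $C\tau^2$ follows by Cauchy–Schwarz. Otherwise it follows from $q_w\ge2^{-m}$. This proves (17).

*Step 2 - Proof of part (a).* If $d<d_0$ or $r=0$, all $q_y$ are at least $c$. Then (2), (16) and Pinsker's inequality show that the $N$-sample laws of $G$ and $G'$ are already within $C/\sqrt L$.

Otherwise, identify $V^\perp$ with $\mathbb R^{d'}$, where $d'\ge d/2$. Let $U\in\mathbb R^{d'\times r}$ have independent entries, uniform on $[-\sqrt{3/d'},\sqrt{3/d'}]$. Write $\theta=(v,a)$ for the visible and thin coordinates, and put $\tilde U\theta=(v,Ua)$. Consider the experiment
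$$X_i=\tilde U\theta^{(i)}+Z_i,\qquad\theta^{(i)}\sim\mu_t,\qquad i\le2N,\tag{18}$$
with standard normal noise $Z_i$.

Lemma 4 in Appendix B and (16) give $\|\mathbb E_t[g_t(\theta^{(1)})\mid X_{1:2N}]\|_2^2\le C/n$. By Lemma 3, the laws of $X_{1:N}$ at $t=0$ and $t=1$ are within $C/\sqrt L$.

Next, replace $U$ by the isometry $U(U^\top U)^{-1/2}$. This turns $\tilde U$ into the restriction of a rotation $\mathsf O$ that fixes $V$. For $H\in\{G,G'\}$, (1) and (17) give
$$D(\tilde UH,\mathsf OH)\le C\tau\|U^\top U-I\|,\qquad\text{while}\quad\mathbb E\|U^\top U-I\|^2\le C/d.$$
By (2), the replacement changes each $N$-sample law by at most $C\sqrt{N/n}$ in total variation.

For large $L$, the laws generated by $\mathsf OG$ and $\mathsf OG'$ are therefore within $\delta$. Applying a further uniform rotation to the data proves (a).

*Step 3 - The cost of orientation.* Let $H\in\mathcal G$, and let $E$ be the span of its atoms. Some unit eigenvector $x\in E$ of $\Lambda_H(I)$, with eigenvalue $\lambda$, satisfies
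$$s:=\eta\int|\langle x,\theta\rangle|\,dH\ge S_n(H)/k,\qquad\eta=(1+\lambda)^{-1/2}.$$
Note that $\eta\|x^\top b(H)\|\le\tau$. For $0<\alpha\le1$, the map $T=I-\alpha\eta\,xx^\top$ therefore satisfies
$$D(TH,H)\le C\alpha\tau,\qquad W_1(TH,H)\ge\alpha s.\tag{19}$$
The first bound follows from (1), and the second from the test function $|\langle x,\cdot\rangle|$.

Suppose now that $d\ge d_0$. Choose $e^{cd}$ unit vectors $u\in E^\perp$ whose pairwise inner products are at most $1/2$ in absolute value. Let $H_u$ be the rotation of $H$ that sends $x$ to $\sqrt{1-\eta^2}\,x+\eta u$ and fixes the orthogonal complement of $x$ in $E$.

By (1) and (2), $N\,\mathrm{KL}(p_{H_u},p_H)\le Cd/L$. For $u\ne u'$, the test function $\mathrm{dist}(\cdot,E+\mathbb Ru')$ gives $W_1(H_u,H_{u'})\ge\sqrt3\,s/2$. By Fano's inequality, every estimator has error at least $cS_n(H)$ with probability at least $2/5$ at some point of $[H]$.

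*Step 4 - Conclusion.* Let $G'$ attain $\Omega_n(G)$. If $d<d_0$, the two-point bound in Step 2 forces an error of $\Omega_n(G)/2$ with probability at least $(1-\delta)/2\ge2/5$. In this case $\tau\le Cn^{-1/2}$, so (19) with a small constant $\alpha$ gives $S_n(G)\le C\Omega_n(G)$.

Let $d\ge d_0$. The rotations in Step 2 fix $V$, so the two random hypotheses are always at distance at least $W_1(P_VG,P_VG')$. Half of this distance is therefore a lower bound on the error, with probability at least $2/5$. Step 3 gives the further lower bounds $cS_n(G)$ and $cS_n(G')$.

For $H\in\{G,G'\}$ and thin $x$, (17) gives $e_x^\top\Lambda_H(I)e_x\le C$. Thus $|\theta_x|\le C\|(I+\Lambda_H(I))^{-1/2}\theta\|$, and so $W_1(H,P_VH)\le CS_n(H)$. Consequently
$$\rho_n(G)\le W_1(P_VG,P_VG')+CS_n(G)+CS_n(G').$$
The largest of the three lower bounds is at least $c\rho_n(G)$. ∎

### A.4 Proof of Corollary 1

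The lower bound follows from the two parts of Theorem 2.

For the upper bound, let $G'$ be indistinguishable from $G$. By equivariance, the probability that $\widehat{\mathcal C}$ has diameter at most $C\rho_n(G)$ is constant on each orbit. It is at least $0.9$ on $[G]$, and hence at least $0.8$ on $[G']$. Coverage holds with probability at least $0.9$ everywhere. An element of $\widehat{\mathcal C}$ therefore has error at most $C\rho_n(G)$ with probability at least $0.7$ on both orbits.

The last assertion follows by taking $n=LN$. ∎

### A.5 Proof of Corollary 2

Constants here may depend on $(x,\pi)$. Let $E=\mathbb R^r$. Since $G$ is centered, $\Lambda_G(I)\asymp\tau^{-2}\Delta^4P_E$. So $S_n(G)\asymp\tau/\Delta$ for small $\tau$.

For small $\tau$ we also have $\Lambda_G(P_E/2)\succeq P_E$. Monotonicity in (3) then gives $Q_G\succeq P_E/2$. Hence $Q_G\asymp P_E+d^{-1/2}(I-P_E)$.

*Step 1 - Upper bound on $\Omega_n$.* Every $G'\in\mathcal N_n(G)$ has $D(G,G')\le C\tau$, by (16) and (17). Compactness in $2k$ dimensions shows that
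$$G'=\sum_j(\pi_j+\alpha_j)\,\delta_{\Delta(x_j+u_j)+v_j},\qquad u_j\in E,\quad v_j\perp E,$$
where $(\alpha,u,v)\to0$ uniformly as $\tau\to0$. For such measures, $W_1(G,G')\asymp\Delta(\|\alpha\|+\|u\|)+\|v\|$.

For a polynomial $f$, the integral of $f(P_E\theta/\Delta)$ against $G'-G$ equals
$$\sum_j\big\{\alpha_jf(x_j)+\pi_j\langle u_j,\nabla f(x_j)\rangle\big\}\tag{20}$$
up to terms quadratic in $(\alpha,u)$. Choosing $f$ of degree $h_2$ with prescribed values and gradients gives $\|\alpha\|+\|u\|\le Cn^{-1/2}\Delta^{-h_2}$. Integrating $f(P_E\theta/\Delta)(I-P_E)\theta$, with $f$ of degree $h_1$ and prescribed values, gives $\|v\|\le Cd^{1/4}n^{-1/2}\Delta^{-h_1}$.

*Step 2 - Lower bound on $\Omega_n$.* By the minimality of $h_2$, some nonzero $(\alpha,u)$ makes (20) vanish for all $f$ of degree below $h_2$. In particular $\sum_j\alpha_j=0$. Scale it to norm $cn^{-1/2}\Delta^{-h_2}$ and take $v=0$.

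By the minimality of $h_1$, some nonzero $v$, with all $v_j$ on one line in $E^\perp$, satisfies $\sum_j\pi_jf(x_j)v_j=0$ for all $f$ of degree below $h_1$. Scale it to norm $cd^{1/4}n^{-1/2}\Delta^{-h_1}$ and take $(\alpha,u)=0$.

In each case the contracted moments change by at most $Ccn^{-1/2}+Cn^{-1}\Delta^{-2m}$. For small $c$ and $\tau$, both measures lie in $\mathcal N_n(G)$. They give the last two terms of the rate. ∎

### A.6 Proof of Corollary 3

We may assume that $\tau$ is below a small constant, since $\rho_n(G)\le3R$. Put $s=2(k-k_0+1)$.

*Step 1 - A local moment comparison.* We show that any $H,H'\in\mathcal G$ within $D$-distance $C\tau$ of $G$ satisfy
$$W_1(H,H')\le C\,D(H,H')^{1/(s-1)}.\tag{21}$$
Choose in each group an atom $z_i$ of mass at least $w_0/k$. By compactness, $H$ and $H'$ each have an atom as close to each $z_i$ as we wish, once $\tau$ is small.

A random direction in the span of the $z_i$ and the atoms of $H,H'$ preserves all their pairwise distances up to a factor $c$, with positive probability. Project onto such a direction. This changes $W_1(H,H')$ by at most a constant factor, and every interval of a sufficiently small constant length contains at most $s$ projected atoms.

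We now use the interpolation argument of [18]. Take a gap of length $g$ between consecutive projected atoms, and interpolate the indicator of the atoms to its left. A divided difference of order $j\ge1$ on consecutive nodes vanishes unless the nodes straddle the gap. In that case the denominator in its recursion is at least $g$, and at least $c$ if $j\ge s$.

The interpolant thus has degree at most $m$ and coefficients at most $Cg^{1-s}$. The gap contributes at most
$$g\min\{1,\ Cg^{1-s}D(H,H')\}\le C\,D(H,H')^{1/(s-1)}$$
to $W_1$. Summing over the gaps proves (21).

*Step 2 - Conclusion.* Let $G'\in\mathcal N_n(G)$, and let $V$ be as in Appendix A.3. For $H\in\{G,G'\}$, (1), (16) and (17) give
$$D(P_VG,P_VG')\le Cn^{-1/2},\qquad D(P_VH,H)\le C\tau,\qquad W_1(P_VH,H)\le C\sqrt\tau.$$
Applying (21) to the projected measures yields $\Omega_n(G)\le C\sqrt\tau+Cn^{-1/(2s-2)}$. Moreover, $\Lambda_G(I)\succeq\tau^{-2}M_2^2$ with $M_2=M_2(G)$, so
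$$S_n(G)^2\le\operatorname{tr}\big[M_2(I+\tau^{-2}M_2^2)^{-1}\big]\le k\tau.$$

If $k_0=k$, then (21) is linear. It gives $\Omega_n(G)\le C\tau$ because $D(G,G')\le C\tau$. Combined with (19) for $\alpha=1$, it also gives $S_n(G)\le C\tau$. ∎

## B Posterior Overlaps

**Lemma 4.** *Consider experiment (18) with $d\ge d_0$ and $N\le n/L$, and write $\mu=\mu_t$. Every function $g$ on the atoms of $\mu$ satisfies*
$$\big\|\mathbb E[g(\theta^{(1)})\mid X_{1:2N}]\big\|_2^2\le C\max_{|w|\le m}q_w\Big(\int g\,\theta_w\,d\mu\Big)^2.$$

*Proof.* We embed (18) in a family of experiments indexed by $\gamma\in[0,2]$, by setting
$$\tilde U\theta=(v,\sqrt\gamma\,a,Ua).$$
The middle block is side information, also observed with standard normal noise. At $\gamma=0$ it is pure noise. Write $X$ for all the data.

Superscripts 1 and 2 denote conditionally independent draws of all the latent variables from their posterior given $X$. Define the overlaps
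$$\omega_y=\langle\tilde U^1e_y,\tilde U^2e_y\rangle,$$
and let $\omega_w$ be their product over the letters of $w$. We have $|\omega_y|\le5$, and $\omega_y=1$ for visible $y$.

Throughout, $p$ is an even integer bounded in terms of $k$, and $\|\cdot\|_{p,\gamma}$ is the $L^p$ norm in experiment $\gamma$. Put
$$\mathcal I_{p,\gamma}(g)=\max_{|w|\le m}\Big(\int g\,\theta_w\,d\mu\Big)^2\|\omega_w\|_{p,\gamma}.$$

*Step 1 - A seminorm.* For bounded Hilbert-valued functions $F,F'$ of the latent variables,
$$\mathbb E\langle F^1,F'^2\rangle^s=\mathbb E\big\langle\mathbb E[F^{\otimes s}\mid X],\ \mathbb E[F'^{\otimes s}\mid X]\big\rangle.\tag{22}$$
Define $[F]_p=\|\langle F^1,F^2\rangle\|_{p,\gamma}^{1/2}$. By (22) and Cauchy–Schwarz, $\|\langle F^1,F'^2\rangle\|_{p,\gamma}\le[F]_p[F']_p$. It follows that $[\cdot]_p$ satisfies the triangle inequality.

Apply this to
$$F_g=\Big(\sqrt{2^\ell/\ell!}\int g(\theta)\,(\tilde U\theta)^{\otimes\ell}d\mu\Big)_{\ell\ge0}.$$
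Expanding in words gives
$$[F_g]_p\le\sum_w\sqrt{2^{|w|}/|w|!}\ \Big|\int g\,\theta_w\,d\mu\Big|\ \|\omega_w\|_{p,\gamma}^{1/2}\le C\,\mathcal I_{p,\gamma}(g)^{1/2}.\tag{23}$$
The last step uses Lemma 1 for $g\mu$, the bound $|\omega_w|\le5^{|w|}|\omega_{w'}|$ for subwords $w'$, and the fact that there are at most $(2k)^\ell$ words of length $\ell$.

*Step 2 - Removing observations.* For distinct indices $i_1,\dots,i_s$ with $s\le p$, we claim that
$$\Big\|\mathbb E\Big[\prod_{l=1}^sg_l(\theta^{(i_l)})\,\Big|\,X\Big]\Big\|_2^2\le C\prod_{l=1}^s\mathcal I_{p,\gamma}(g_l).\tag{24}$$

Condition on the remaining observations $X^-$. Apply Lemma 2 to the conditional law of $(\tilde U\theta^{(i_l)})_{l\le s}$, and to the signed measure obtained by weighting with $\prod_lg_l$. Given $X^-$, the $\theta^{(i_l)}$ are i.i.d. with law $\mu$ and independent of $U$. So the left side of (24) is at most
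$$C\big\|\mathbb E[F_{g_1}\otimes\dots\otimes F_{g_s}\mid X^-]\big\|_2^2.$$
Conditioning on all of $X$ can only increase this quantity. Then (22), Hölder's inequality and (23) prove (24).

For thin $x$, let $\mathbf a=(\theta^{(i)}_x)_{i\le2N}$ and $\Gamma_x=\langle\mathbf a^1,\mathbf a^2\rangle$. Expand $\mathbb E\Gamma_x^p$ by (22), group equal sample indices, and apply (24).

After summation, an index that appears once contributes $CN\mathcal I_{p,\gamma}(\theta_x)$. A repeated index contributes at most $CN\tau^2\le Cd$, because $\int\theta_x^2\,d\mu\le C\tau$. Each repeated index occupies at least two of the $p$ positions. Therefore
$$\|\Gamma_x\|_{p,\gamma}\le C\big\{N\,\mathcal I_{p,\gamma}(\theta_x)+\sqrt d\big\}.\tag{25}$$

*Step 3 - Removing coordinates.* Let $\gamma\le1$ and put $\gamma^+=\gamma+6rp/d'$, which is at most 2 for large $d_0$. We prove that, for thin $x$,
$$\|\omega_x\|_{p,\gamma}\le\gamma+C\big\{d^{-1/2}+d^{-1}\|\Gamma_x\|_{p,\gamma^+}\big\}.\tag{26}$$

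Write $u_j=U_{jx}$. By (22),
$$\mathbb E(\omega_x-\gamma)^p=\sum_{j_1,\dots,j_p}\big\|\mathbb E[u_{j_1}\cdots u_{j_p}\mid X]\big\|_2^2.\tag{27}$$
Fix one tuple. Let $J'$ be its set of indices, and let $J\subset J'$ consist of the $s$ indices that appear exactly once. Let $f(X)$ be bounded with $\|f\|_2\le1$.

For $j\in J$, coordinate $j$ of the last block of the data is a vector in $\mathbb R^{2N}$. Write its noise as $(\zeta_j+\zeta_j')/\sqrt2$, with independent standard normal vectors. Let $X^+$ be the data with each $\zeta_j'/\sqrt2$ removed, and let $\tilde f(X^+)=\mathbb E_{\zeta'}f(X)$.

The mixed gradient of $\tilde f$ in these $s$ coordinates is
$$T=2^{s/2}\,\mathbb E_{\zeta'}\Big[f(X)\bigotimes_{j\in J}\zeta_j'\Big].$$
It is a function of $X^+$, and Bessel's inequality gives $\mathbb E\|T\|^2\le2^s$.

Our uniform variables satisfy $\mathbb E[u\,h(u)]=\mathbb E[\kappa(u)h'(u)]$ with $\kappa(u)=(3/d'-u^2)/2$. Integrating by parts once in each $u_j$, $j\in J$, gives
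$$\mathbb E[u_{j_1}\cdots u_{j_p}f]=\mathbb E\big[W\langle\mathbf a^{\otimes s},T\rangle\big].$$
Here $W$ depends only on the rows $U_{J'}$, and $|W|\le Cd^{-s-(p-s)/2}$. Taking the supremum over $f$, the corresponding term of (27) is at most
$$Cd^{-2s-(p-s)}\,\big\|\mathbb E[\mathbf a^{\otimes s}\mid X^+,U_{J'}]\big\|_2^2.$$

The pair $(X^+,U_{J'})$ can be simulated from the data of experiment $\gamma^+$, with the correct joint law with the $\theta^{(i)}$. To do so, discard the coordinates in $J'$ and draw the rows $U_{J'}$ afresh. The required replacement coordinates and the side information together form a Gaussian linear observation of each thin vector $a$, with information matrix at most
$$\gamma I+2U_{J'}^\top U_{J'}\preceq\gamma^+I.$$
They can therefore be generated from the side information at level $\gamma^+$.

By Jensen's inequality and (22), the squared norm above is at most $\|\Gamma_x\|_{p,\gamma^+}^s$. At most $Cd^{s+(p-s)/2}$ tuples have exactly $s$ unrepeated indices. Hence (27) is at most
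$$C\sum_{s=0}^pd^{-(p-s)/2}\big(d^{-1}\|\Gamma_x\|_{p,\gamma^+}\big)^s,$$
which proves (26).

*Step 4 - Closing the recursion.* Combine (25) and (26), and use $N/d\le1/(L\tau^2)$. For thin $x$ and $\gamma\le1$,
$$\|\omega_x\|_{p,\gamma}\le\gamma+Cd^{-1/2}+\frac C{L\tau^2}\max_{|w|\le m}\Big(\int\theta_x\theta_w\,d\mu\Big)^2\|\omega_w\|_{p,\gamma^+}.\tag{28}$$

Order the thin directions so that $q_1\ge\dots\ge q_r$. Put $p_j=2(2k)^{r-j+1}$ and
$$\Theta_j=\sup_{j\le x\le r,\ 0\le\gamma\le2}\frac{\|\omega_x\|_{p_j,\gamma}}{q_j+\gamma}<\infty.$$
We show by induction on $j$ that $\Theta_j\le C$. For $\gamma>1$ the ratio is at most 5. For $\gamma\le1$, use (28) with $p=p_j$. Note that $d^{-1/2}\le2q_j$ and $\gamma^+\le\gamma+Cq_j$. There are two kinds of words.

- Suppose that $w$ contains a thin letter $y\ge j$. Bounding the other factors by 5 gives $\|\omega_w\|_{p_j,\gamma^+}\le C\Theta_j(q_j+\gamma)$. By (17), this word contributes at most $C\Theta_j(q_j+\gamma)/L$.
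- Otherwise, every thin letter of $w$ is below $j$. Since $mp_j\le p_y$ for $y<j$, Hölder's inequality and the induction hypothesis give $\|\omega_w\|_{p_j,\gamma^+}\le C(q_w+\gamma^+)$. By (17), this word contributes at most $C(q_x+\gamma^+)\le C(q_j+\gamma)$.

Thus $\Theta_j\le C+C\Theta_j/L$. For large $L$ this gives $\Theta_j\le C$.

At $\gamma=0$, we conclude that $\|\omega_y\|_{4k,0}\le Cq_y$ for every $y$. Hölder's inequality then gives $\|\omega_w\|_{2,0}\le Cq_w$ for $|w|\le m$. The lemma follows from (24) with $s=1$ and $p=2$. ∎
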